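\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title{Supramenability and Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the control of quasiconvex subgroups under long Dehn fillings to construct a finitely generated supramenable group of exponential growth, answering a question of Rosenblatt from 1974. The direct square of this group is not supramenable, so supramenability is not preserved by direct products. Additionally, the group contains a Morse element. This gives an amenable group, not virtually cyclic, with cut points in every asymptotic cone, as asked for by Olshanskii, Osin and Sapir.
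\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is \emph{supramenable} if for each non-empty $A\subseteq G$ there is a left-invariant finitely additive measure on the subsets of $G$, with values in $[0,\infty]$, which gives $A$ measure $1$. Rosenblatt \cite{Ros} introduced this notion, showed that groups of subexponential growth are supramenable, and asked whether the converse holds for finitely generated groups. A companion question is whether the direct product of two supramenable groups is supramenable. See \cite[Chapter 12]{Wagon} and \cite{KMR} for both questions.

A finitely generated group fails to be supramenable exactly when the binary tree admits an injective Lipschitz map into it. The usual proofs of exponential growth produce such a tree, often as a free subsemigroup. A counterexample must therefore avoid uncountably many trees while retaining its growth.

In this paper, we show that in a virtually special hyperbolic group all the trees with a given Lipschitz constant are caught by a single quasiconvex subgroup of infinite index. We then make that subgroup finite by a sequence of Dehn fillings, and use results of Groves and Manning \cite{GM} to keep track of the images of certain subgroups. The outcome is the following.

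\begin{thmA}\label{t:main}
Let $G$ be a non-elementary virtually special hyperbolic group, and let $g\in G$ have infinite order. Then $G$ has a residually finite quotient $M$ so that
\begin{enumerate}
\item $M$ is supramenable;
\item $M\times M$ is not supramenable, and $M$ has exponential growth; and
\item the image of $g$ is a Morse element of $M$.
\end{enumerate}
Moreover, given a finite-index normal subgroup $E$ of $G$ and a finite collection $\mc W$ of quasiconvex subgroups, one can arrange that $\ker(G\to M)\le E$ and that each member of $\mc W$ has separable image in $M$.
\end{thmA}

Taking $G$ to be free of rank $2$ answers both questions in the negative.

\begin{corA}\label{c:Ros}
There is a $2$--generated supramenable group of exponential growth. The class of supramenable groups is not closed under direct products.
\end{corA}

Our second application concerns asymptotic cones. An element is \emph{Morse} if its powers form a quasigeodesic $q$, and quasigeodesics with endpoints on $q$ stay within a distance of $q$ depending only on their constants. By \cite[Proposition 3.24]{DMS}, every asymptotic cone of a group with a Morse element has cut points. Since supramenable groups are amenable, we obtain the following.

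\begin{corA}\label{c:cones}
There is a finitely generated amenable group which is not virtually cyclic, contains a Morse element, and has cut points in all of its asymptotic cones.
\end{corA}

Olshanskii, Osin and Sapir constructed amenable groups, not virtually cyclic, for which \emph{some} asymptotic cone is a tree, and asked whether there can be cut points in all cones \cite[\S7]{OOS}. No such group satisfies a law \cite{DS}. Our groups are infinitely presented, and we say nothing about the finitely presented case of any of these questions.

\subsection{On earlier work}

Rosenblatt's question has a positive answer for solvable groups \cite{Ros} and for elementary amenable groups \cite{Chou}, since in these classes exponential growth forces a free subsemigroup. Grigorchuk \cite{Gri} found amenable groups without free subsemigroups which are not supramenable. The description of supramenability by Lipschitz maps appears in work of Kellerhals, Monod and R{\o}rdam \cite{KMR}.

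The method of making a quasiconvex subgroup finite by induction on its height is due to Agol, Groves and Manning \cite{AGM}, \cite[Appendix A]{VH}. They control subgroups which are full with respect to the peripheral structure, as the subgroup being made finite is. The results of \cite{GM} remove that restriction. We use them both to keep this subgroup away from $g$ and to follow the members of $\mc W$, which need not be full. Fournier-Facio \cite{FF} has previously iterated Wise's Malnormal Special Quotient Theorem to obtain residually finite limits, and we get residual finiteness in the same way. The argument in Section \ref{s:traps} is modeled on winning strategies for Schmidt's game \cite{Sch}. The recursion in Section \ref{s:product} is in the spirit of two-tape simulations such as \cite{HS}.

\subsection{Outline}

Section \ref{s:background} collects the results we quote. In Section \ref{s:sparse} we build periodic families of hyperplanes which are locally sparse but are crossed by every conjugate of a power of $g$. In Section \ref{s:traps} we show that a complementary region of such a family catches every Lipschitz tree. In Section \ref{s:fillings} we show that suitable fillings preserve the Morse constants of $g$, and do not identify words in which long powers of $g$ occur regularly. Section \ref{s:product} finds a binary tree among pairs of such words. Theorem \ref{t:main} is proved in Section \ref{s:application}.

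\section{Background}\label{s:background}

A finitely generated group $G$ comes with a finite generating set $S$ and the left-invariant word metric $d_G$. Quotients of $G$ are generated by the image of $S$.

\begin{definition}
An \emph{$L$--tree} in $G$ is an injective map $t\colon\{0,1\}^*\to G$ so that $d_G(t(w),t(wi))\le L$ for each finite word $w$ and each $i\in\{0,1\}$.
\end{definition}

\begin{lemma}[cf.\ \cite{KMR}]\label{l:tree}
A finitely generated group is supramenable if and only if it contains no $L$--tree for any $L$.
\end{lemma}
\begin{proof}
By Tarski's theorem \cite[Chapter 9]{Wagon}, $G$ fails to be supramenable exactly when some non-empty $A\subseteq G$ is paradoxical. This means that there are injections $\sigma_0,\sigma_1\colon A\to A$ with disjoint images so that $\sigma_i(x)x^{-1}$ takes finitely many values. Given these, choose $x\in\sigma_1(A)$ and replace each $\sigma_i$ by $\sigma_0\sigma_i$, so that $x$ lies in neither image. Then $t(w_1\cdots w_n)=(\sigma_{w_n}\cdots\sigma_{w_1}(x))^{-1}$ is an $L$--tree for some $L$. Conversely, an $L$--tree defines such injections by $\sigma_i(t(w)^{-1})=t(wi)^{-1}$.
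\end{proof}

\subsection{Dehn filling}
Let $G$ be hyperbolic and let $\mc P$ be a finite almost malnormal collection of infinite quasiconvex subgroups. Then $(G,\mc P)$ is relatively hyperbolic \cite[Theorem 7.11]{Bow}, and quasiconvex subgroups of $G$ are relatively quasiconvex \cite[Theorem 1.5]{Hru}. Let $X$ be the cusped space of \cite{GM08}, built from a generating set containing $S$, so that $d_X\le d_G$ on $G$. The \emph{depth} of a vertex of $X$ is its distance from $G$.

Normal subgroups $N_P\unlhd P$ determine a \emph{filling} $\pi\colon G\to\ol G$, whose kernel is the normal closure of their union. It is \emph{peripherally finite} if each $P/N_P$ is finite. The quotient $\ol X=\ker(\pi)\backslash X$ is a cusped space for $\ol G$, and $\pi\colon X\to\ol X$ preserves depth. Bars denote images under $\pi$. An assertion holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ miss a certain finite subset of $G\smallsetminus\{1\}$.

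\begin{theorem}[\cite{Osin,GM08}; see {\cite[\S2]{GM}}]\label{t:fill}
There is a $\delta\ge1$ so that for each $r$, and all sufficiently long fillings:
\begin{enumerate}
\item each $P/N_P$ embeds in $\ol G$, and $\ol G$ is hyperbolic relative to these subgroups;
\item $X$ and $\ol X$ are $\delta$--hyperbolic; and
\item $\pi$ is isometric on each ball of radius $r$ in $X$ centered in $G$.
\end{enumerate}
\end{theorem}

We need two standard facts about geodesics in $X$.

\begin{lemma}[{\cite[\S\S7--8]{Hru}}]\label{l:thick}
For each $\kappa$ there is a $c$ so that if $p$ is a $(\kappa,\kappa)$--quasigeodesic in $G$ and $\gamma$ is a geodesic in $X$ with the same endpoints, then every vertex of $\gamma\cap G$ is within $d_G$--distance $c$ of $p$.
\end{lemma}

\begin{lemma}[{\cite[Proposition A.6]{MMP}}]\label{l:penetrate}
Let $H\le G$ be relatively quasiconvex. There is an $r$ so that if a geodesic with endpoints in $H$ reaches depth $r$ in the horoball over $xP$, then $H\cap xPx^{-1}$ is infinite.
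\end{lemma}

Let $B\le P$ and let $T\subseteq P$ be finite. Following \cite[\S3]{GM}, a subgroup $N\unlhd P$ is \emph{$(B,T)$--wide} if $T\cap BN\subseteq B$. A filling is \emph{sufficiently $H$--wide} if its kernels have this property for large enough $T$, as $B$ runs over the peripheral subgroups of $H$, conjugated into members of $\mc P$.

\begin{theorem}[{\cite[\S4]{GM}}]\label{t:wide}
Let $H\le G$ be relatively quasiconvex and let $F\subseteq G\smallsetminus H$ be finite. For all sufficiently long and $H$--wide fillings:
\begin{enumerate}
\item\label{w:qc} $\ol H$ is relatively quasiconvex;
\item\label{w:sep} $\pi(F)\cap\ol H=\emptyset$; and
\item\label{w:shadow} each geodesic in $\ol X$ with endpoints in $\ol H$ lies within $3\delta+2$ of the image of a geodesic in $X$ with endpoints in $H$.
\end{enumerate}
\end{theorem}

The first two assertions are Propositions 4.5 and 4.7 of \cite{GM}. The third combines Corollary 4.3 and Lemma 4.4 of that paper.

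\subsection{Virtually special groups}
We call a hyperbolic group \emph{virtually special} if a finite-index subgroup is the fundamental group of a compact special cube complex. In such a group all quasiconvex subgroups, including the trivial one, are separable \cite{HW}. Assume for the rest of this section that $G$ is virtually special.

\begin{definition}
An assertion holds for \emph{sufficiently deep} fillings if there are finite-index subgroups $\dot P\le P$ so that it holds whenever $N_P\le\dot P$ for all $P\in\mc P$.
\end{definition}

Note that the choice $N_P=\{1\}$ is always allowed.

\begin{lemma}\label{l:deep}
Let $H\le G$ be quasiconvex. An assertion which holds for sufficiently long and $H$--wide fillings holds for sufficiently deep fillings.
\end{lemma}
\begin{proof}
Deep fillings are long because each $P$ is residually finite. The peripheral subgroups $H\cap xPx^{-1}$ of $H$ are quasiconvex, hence separable, so deep fillings are $H$--wide by \cite[Lemma 5.2]{GM}.
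\end{proof}

\begin{theorem}[Wise \cite{Wise}; see {\cite[Corollary 2.8]{AGM16}}]\label{t:MSQT}
For all sufficiently deep peripherally finite fillings, $\ol G$ is hyperbolic and virtually special.
\end{theorem}

The \emph{height} of $K\le G$ is the largest $n$ for which there are distinct cosets $x_1K,\ldots,x_nK$ with $\bigcap x_iKx_i^{-1}$ infinite. Finite subgroups have height $0$, and quasiconvex subgroups have finite height \cite{GMRS}.

\begin{theorem}[{\cite[Appendix A]{VH}; see also \cite[\S7]{GM}}]\label{t:height}
Let $K\le G$ be infinite and quasiconvex. There is a finite almost malnormal collection $\mc P_K$ of infinite quasiconvex subgroups, each having a finite-index subgroup inside $K$, with the following property. For all sufficiently deep peripherally finite fillings of $(G,\mc P_K)$, the subgroup $\ol K$ is quasiconvex in $\ol G$ and has smaller height than $K$.
\end{theorem}

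Here $\mc P_K$ consists of the commensurators of the minimal infinite intersections of $K$ with its conjugates, up to conjugacy.

\section{Sparse families of hyperplanes}\label{s:sparse}

In this section and the next, $G$ is a virtually special hyperbolic group and $g\in G$ has infinite order.

By \cite[\S\S3--4]{HW}, some finite-index normal subgroup $G'$ of $G$ acts freely, cocompactly and without inverting hyperplanes on a CAT(0) cube complex $C$, which embeds equivariantly as a convex subcomplex of the Davis complex of a finitely generated right-angled Coxeter group containing $G'$. The Tits representation places this Coxeter group in some $\mathrm{GL}_d(\bZ)$. Each hyperplane $U$ of $C$ therefore determines a reflection $r_U\in\mathrm{GL}_d(\bZ)$. The map $U\mapsto r_U$ is injective, and $r_{xU}=xr_Ux^{-1}$ for $x\in G'$.

We use the combinatorial metric on the vertices of $C$, and fix a vertex $o$. The distance to a hyperplane means the distance to its carrier. An element $h\in G'$ \emph{crosses} $U$ if, for each vertex $v$, the vertices $h^nv$ and $h^{-n}v$ lie on opposite sides of $U$ for all large $n$.

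\begin{lemma}\label{l:residues}
Let $h\in G'$ be non-trivial. There is a $c$ so that, for each $k$, the reflections in the hyperplanes crossed by $h$ represent at least $3^{k-c}$ classes modulo $3^k$.
\end{lemma}
\begin{proof}
By \cite{Hag}, $h$ translates along a combinatorial geodesic. Let $U$ be dual to an edge of this axis. A geodesic meets each hyperplane at most once, so the hyperplanes $h^nU$ are distinct. Only finitely many of them separate a given vertex $v$ from a given vertex $v'$ of the axis, so $h^nv$ and $h^nv'$ lie on the same side of $U$ when $|n|$ is large. Hence $h$ crosses $U$, and so crosses each $h^nU$.

Choose $e\ge1$ with $h^e\equiv I\pmod 3$. Conjugation by $h^e$ is an automorphism $T=I+3A$ of the lattice of $d\times d$ integer matrices. Let $3^c$ be the largest power of $3$ dividing the non-zero matrix $Tr_U-r_U$. For $j\ge1$,
\[
I+T+\cdots+T^{j-1}=j\sum_{i=1}^{j}\binom{j-1}{i-1}\frac{3^{i-1}}{i}A^{i-1}.
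\]
For $i\ge2$ the number $3^{i-1}/i$ has positive $3$--adic valuation, so the sum on the right is invertible over the $3$--adic integers. Applying both sides to $Tr_U-r_U$, we see that for $k\ge c$ the congruence $T^jr_U\equiv r_U\pmod{3^k}$ forces $3^{k-c}\mid j$. The matrices $T^jr_U=r_{h^{ej}U}$ with $0\le j<3^{k-c}$ are therefore distinct modulo $3^k$.
\end{proof}

Let $g'=g^{[G:G']}$. The point of the next result is that $m$ does not depend on $D$.

\begin{proposition}\label{p:sparse}
Let $m=2d^2$. For each $D$ there are a finite-index subgroup $G''\le G'$ and a $G''$--invariant set $\Lambda$ of hyperplanes so that
\begin{enumerate}
\item\label{sp:few} each vertex is within distance $D$ of at most $m$ members of $\Lambda$;
\item\label{sp:base} $o$ is within distance $D$ of no member of $\Lambda$; and
\item\label{sp:cross} each $G$--conjugate of $g'$ crosses some member of $\Lambda$.
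\end{enumerate}
\end{proposition}
\begin{proof}
Let $q=3^k$ and let $G''$ be the kernel of reduction modulo $q$ on $G'$, so $[G':G'']\le q^{d^2}$. Select each $d\times d$ matrix over $\bZ/q$ independently with probability $q^{-1/2}$, and let $\Lambda$ consist of those $U$ for which the reduction of $r_U$ is selected. This set is $G''$--invariant. We show that the probability that any of the three conditions fails tends to $0$ as $k\to\infty$.

There are finitely many $G'$--orbits of vertices, and finitely many hyperplanes within $D$ of each vertex. So for large $k$, the hyperplanes within $D$ of any one vertex have distinct reflections modulo $q$. There are $O(q^{d^2})$ orbits of vertices under $G''$. Thus \eqref{sp:few} fails with probability $O(q^{d^2}q^{-(m+1)/2})=O(q^{-1/2})$. Condition \eqref{sp:base} also fails with probability $O(q^{-1/2})$.

The $G$--conjugates of $g'$ fall into finitely many $G'$--conjugacy classes, so a single $c$ in Lemma \ref{l:residues} works for all of them. They fall into $O(q^{d^2})$ conjugacy classes under $G''$, and it is enough to check one element of each. Thus \eqref{sp:cross} fails with probability $O\big(q^{d^2}\exp(-3^{-c}q^{1/2})\big)$.
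\end{proof}

\section{Existence of traps}\label{s:traps}

\begin{definition}
A subgroup $K\le G$ is an \emph{$L$--trap} if no quotient of $G$ in which $K$ has finite image contains an $L$--tree. We say that $K$ \emph{avoids} $g$ if it contains no conjugate of $g^n$ for any $n\neq0$.
\end{definition}

Given a set $\Lambda$ of hyperplanes, let $R_\Lambda$ be the set of vertices of $C$ which are not separated from $o$ by any member of $\Lambda$. The next lemma says that a Lipschitz tree branches often enough for some branch to dodge every hyperplane of a sparse family.

\begin{lemma}\label{l:dodge}
For all $m,\lambda,\beta\ge1$ there is a $D$ with the following property. Suppose that $\Lambda$ satisfies \eqref{sp:few} and \eqref{sp:base} of Proposition \ref{p:sparse}. Suppose that $f\colon\{0,1\}^*\to C^{(0)}$ is $\lambda$--Lipschitz, is at most $\beta$--to--one, and sends the empty word to $o$. Then $f^{-1}(R_\Lambda)$ is infinite.
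\end{lemma}
\begin{proof}
Suppose that $C^{(1)}$ has $\delta$--thin triangles and valence at most $\Delta\ge2$, so a ball of radius $\rho$ has at most $\Delta^{\rho+1}$ vertices. For an integer $n$ put
\[
r=\lceil\sqrt n\,\rceil,\qquad \rho=\delta\log_2(\lambda n)+\delta+\lambda+1,\qquad D=\lambda n+r .
\]
Since $\rho=O(\log n)$, we can fix $n$ so large that
\begin{equation}\label{e:n}
\beta\Delta^{2r+1}2^{-n}+m\beta\Delta^{\rho+1}2^{-(r-\rho)/\lambda}<1 .
\end{equation}
Call a word $w$ \emph{safe} if $f(w)$ lies in $R_\Lambda$ and has distance at least $r$ from every member of $\Lambda$. The empty word is safe. It suffices to show that every safe word has a safe extension by $n$ letters.

Let $w$ be safe. Choose letters $w_1,\ldots,w_n$ uniformly and independently, and put $x_i=f(ww_1\cdots w_i)$. At most $\beta$ words map to a given vertex $y$, so
\begin{equation}\label{e:hit}
\Pr(x_i=y\text{ for some }i\ge j)\le\beta2^{-j}.
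\end{equation}
In particular, the first term of \eqref{e:n} bounds the probability that $d(x_0,x_n)\le2r$.

Let $U$ be one of the at most $m$ members of $\Lambda$ within $D$ of $x_0$. Let $u_0$ be the vertex of the carrier of $U$ nearest to $x_0$, and let $z$ be the vertex at distance $r$ from $x_0$ on a geodesic to $u_0$. As the carrier is convex, each of its vertices $u$ is joined to $x_0$ by a geodesic through $u_0$ and $z$.

Suppose that the Gromov product $(x_n\mid u)_{x_0}$ is at least $r$ for some such $u$. Then $z$ is within $\delta$ of a geodesic $[x_0,x_n]$. Joining consecutive $x_i$ by geodesics gives a path of length at most $\lambda n$, whose $(\delta\log_2(\lambda n)+1)$--neighborhood contains $[x_0,x_n]$ by \cite[III.H.1.6]{BH}. Hence some $x_i$ is within $\rho$ of $z$, and necessarily $i\ge(r-\rho)/\lambda$. By \eqref{e:hit}, this has probability at most $\beta\Delta^{\rho+1}2^{-(r-\rho)/\lambda}$.

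By \eqref{e:n}, there is a choice of letters for which $d(x_0,x_n)>2r$, and $(x_n\mid u)_{x_0}<r$ for all $U$ and $u$ as above. For these $u$,
\[
d(x_n,u)=d(x_0,x_n)+d(x_0,u)-2(x_n\mid u)_{x_0}>r .
\]
Moreover $U$ does not separate $x_0$ from $x_n$. Otherwise some $u$ would lie on $[x_0,x_n]$, giving $(x_n\mid u)_{x_0}=d(x_0,u)\ge r$. The remaining members of $\Lambda$ are farther than $\lambda n+r$ from $x_0$, so they are farther than $r$ from all of $[x_0,x_n]$. Thus $ww_1\cdots w_n$ is safe.
\end{proof}

\begin{proposition}\label{p:trap}
For every $L\ge1$, the group $G$ contains a quasiconvex $L$--trap which avoids $g$.
\end{proposition}
\begin{proof}
Choose representatives $1=y_1,\ldots,y_\beta$ for the cosets of $G'$, and define $\phi\colon G\to C^{(0)}$ by $\phi(xy_i)=xo$ for $x\in G'$. This map is $G'$--equivariant, Lipschitz, and at most $\beta$--to--one. So there is a $\lambda$ for which $\phi\circ t$ is $\lambda$--Lipschitz for every $L$--tree $t$. Take $D$ from Lemma \ref{l:dodge} with $m=2d^2$, and then take $G''$ and $\Lambda$ from Proposition \ref{p:sparse}. Let $K$ be the stabilizer of $R=R_\Lambda$ in $G''$.

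The members of $\Lambda$ cut $C^{(0)}$ into convex regions which are permuted by $G''$. Hence two vertices of $R$ in the same $G''$--orbit are in the same $K$--orbit, and $K$ has finitely many orbits in $R$. It follows that $K$ is quasiconvex, and that $\phi^{-1}(R)$ is a finite union of cosets $Kx$.

If $K$ did not avoid $g$, it would contain a positive power of some conjugate $h$ of $g'$. The orbit of $o$ under this power would lie in $R$. This is impossible, since $h$ crosses a member of $\Lambda$.

Finally, let $\pi\colon G\to Q$ be a quotient with $\pi(K)$ finite, and suppose that $Q$ contains an $L$--tree. Translate it so that its root is $1$, and lift it one edge at a time. This gives an $L$--tree $t$ in $G$, rooted at $1$, with $\pi\circ t$ injective. By Lemma \ref{l:dodge}, infinitely many values of $t$ lie in $\phi^{-1}(R)$. But that set has finite image in $Q$, a contradiction.
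\end{proof}

\section{Properties of deep fillings}\label{s:fillings}

In this section we identify what can be kept while a trap is made finite. Throughout, $G$ is hyperbolic, $S$ contains two elements $a$ and $b$, and $a$ has infinite order. We let $Z$ be an almost malnormal virtually cyclic subgroup containing $a$.

\subsection{Words}
By a \emph{language} we mean a set of positive words in $a$ and $b$ which is closed under taking subwords. We regard it as a subtree of the Cayley tree of the abstract free group on $a,b$, with metric $d_F$.

\begin{definition}
A language $\mc L$ is \emph{embedded} in $G$ if there is a $\kappa\ge1$ so that $d_G(u,v)\ge d_F(u,v)/\kappa$ for all $u,v\in\mc L$. We write $\mc L(\nu,\tau)$ for the language of those words in $\mc L$ in which every subword of length $\tau$ contains $a^\nu$.
\end{definition}

Distinct words of an embedded language represent distinct elements. In the next lemma it is important that $\nu$ is chosen before $\tau$.

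\begin{lemma}\label{l:words}
Let $\mc P$ be a finite almost malnormal collection of infinite quasiconvex subgroups, each avoiding $a$, and let $\mc L$ be embedded in $G$. For all large $\nu$, all $\tau$, and all sufficiently long fillings of $(G,\mc P)$, the language $\mc L(\nu,\tau)$ is embedded in $\ol G$.
\end{lemma}
\begin{proof}
Let $u,v\in\mc L$. The segment from $u$ to $v$ in the tree $\mc L$ maps to a $(\kappa,0)$--quasigeodesic $p$ in $G$. Let $\gamma$ be a geodesic in $X$ with the same endpoints. Consider an excursion of $\gamma$ into the horoball over a coset $xP$, with endpoints $y,y'\in xP$. By Lemma \ref{l:thick}, there is a subpath $p'$ of $p$ whose endpoints are within $c$ of $y$ and $y'$. Since $P$ is quasiconvex, $p'$ lies in the $c'$--neighborhood of $xP$ in $G$. The constants $c$ and $c'$ depend only on $(G,\mc P)$ and $\kappa$.

Let $\nu$ be at least the number of elements of $G$ of length at most $c'$. We claim that $p'$ has no subpath labeled $a^{\pm\nu}$. Otherwise $p'$ has vertices $za^i=xp_if_i$ for $0\le i\le\nu$, with $p_i\in P$ and $f_i$ of length at most $c'$. Then $f_i=f_j$ for some $i<j$, so $za^{j-i}z^{-1}\in xPx^{-1}$. This is impossible because $P$ avoids $a$.

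Now suppose that $u,v\in\mc L(\nu,\tau)$. The label of $p'$ is the inverse of a subword of $u$ followed by a subword of $v$. By the claim, $p'$ has length less than $2\tau$, so $d_G(y,y')\le2\tau+2c$. This holds for every excursion. Therefore the depth of $\gamma$ is bounded independently of $u$ and $v$, and $d_G(u,v)\le\kappa'd_X(u,v)$ for a constant $\kappa'$ independent of $u$ and $v$.

By the bound on depth and Theorem \ref{t:fill}, for sufficiently long fillings all of the paths $\pi(\gamma)$ are $10\delta$--local geodesics in $\ol X$. Such a path is a geodesic if its length is at most $10\delta$, and is always a $(7/3,2\delta)$--quasigeodesic \cite[III.H.1.13]{BH}. In either case,
\[
d_{\ol G}(\ol u,\ol v)\ge d_{\ol X}(\ol u,\ol v)\ge\tfrac15\, d_X(u,v)\ge\frac{d_F(u,v)}{5\kappa\kappa'}.\qedhere
\]
\end{proof}

\subsection{Morse constants}
The Morse constants of $Z$ have to survive infinitely many fillings, so we define them in a way which involves no loss.

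\begin{definition}
A \emph{$k$--path} is an edge path $p\colon I\to G$, where $I\subseteq\bZ$ is a possibly infinite interval, so that $d_G(p(i),p(j))\ge|i-j|/k-k$ for all $i,j$. It is \emph{anchored} if it lies in some bounded neighborhood of $Z$ and sends any endpoints of $I$ into $Z$. Let $\mu_G(k)$ be the supremum of the distances from $Z$ to vertices of anchored $k$--paths.
\end{definition}

Since $Z$ is quasiconvex, stability of quasigeodesics and slimness of quadrilaterals show that $\mu_G(k)$ is finite.

\begin{lemma}\label{l:morse}
Let $\mc P$ be a finite almost malnormal collection of infinite quasiconvex subgroups, with $Z\in\mc P$, and let $k\ge1$. For all sufficiently long fillings with $N_Z=\{1\}$, we have $\mu_{\ol G}(k)\le\mu_G(k)$.
\end{lemma}
\begin{proof}
We first find a bound for $\mu_{\ol G}(k)$ which does not depend on the filling. Let $f(r)$ be the greatest word length of an element of $G$ within distance $r$ of $1$ in $X$. Paths in $\ol X$ lift to $X$, so $d_{\ol G}(x,y)\le f(d_{\ol X}(x,y))$ for all $x,y\in\ol G$.

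For $x\in\ol G$, let $\rho(x)\in\ol Z$ be a point of the horoball over $\ol Z$ nearest to $x$. Horoballs are uniformly quasiconvex \cite[Lemma 3.26]{GM08}, so there is a $c=c(\delta)$ for which
\[
d_{\ol X}(x,y)\le d_{\ol X}(x,\ol Z)\quad\Longrightarrow\quad d_{\ol X}(\rho(x),\rho(y))\le c .
\]
Fix an integer $r>2kf(c)$, and let $p$ be an anchored $k$--path in $\ol G$. Consider a subpath from $x$ to $y$, of length $\ell$, all of whose vertices have $\ol X$--distance at least $r$ from $\ol Z$. Cutting it into pieces of length at most $r$ gives $d_{\ol G}(\rho(x),\rho(y))\le f(c)(\ell/r+1)$. Hence
\[
\frac\ell k-k\le\frac{\ell}{2k}+f(c)+f\big(d_{\ol X}(x,\ol Z)\big)+f\big(d_{\ol X}(y,\ol Z)\big).
\]
As $p$ stays at bounded distance from $\ol Z$, such subpaths have bounded length. The endpoints of a maximal one are at distance exactly $r$ from $\ol Z$, so its length is at most $\ell_1=2k(k+f(c)+2f(r))$. Thus $p$ lies within $d_{\ol G}$--distance $D=\ell_1+f(r)$ of $\ol Z$.

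We now improve the bound. There is an $\ell_2$ with the following property. Let $q$ be a $k$--path in $G$, lying within $D$ of $Z$, and defined on a finite interval containing $0$. If each endpoint $i$ of the interval has either $q(i)\in Z$ or $|i|\ge\ell_2$, then $d_G(q(0),Z)\le\mu_G(k)$. Indeed, counterexamples with $\ell_2\to\infty$ could be translated by $Z$ so that $q(0)$ is within $D$ of $1$. A subsequence would converge to an anchored $k$--path violating the definition of $\mu_G(k)$.

Fillings with $N_Z=\{1\}$ are $Z$--wide. By Theorem \ref{t:wide}\eqref{w:sep}, we may assume that no element of $G\smallsetminus Z$ of length at most $2D+\ell_2$ maps into $\ol Z$. Take any vertex of $p$. After reparametrizing and translating by $\ol Z$, it is $p(0)$ and has length at most $D$. Lift the part of $p$ over $[-\ell_2,\ell_2]$ to a path $q$ in $G$ with $q(0)$ of length at most $D$. Lifting does not decrease distances, so $q$ is a $k$--path. By our assumption on the filling, $q$ lies within $D$ of $Z$, and $q(i)\in Z$ whenever $p(i)\in\ol Z$. Therefore $d_{\ol G}(p(0),\ol Z)\le d_G(q(0),Z)\le\mu_G(k)$.
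\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{p:step}
Suppose that $G$ is virtually special, that $\mc L$ is embedded in $G$, and that $K$ is an infinite quasiconvex subgroup avoiding $a$. Let $\mc W$ be a finite collection of quasiconvex subgroups. For all large $\nu$, all $\tau$ and $n$, and all sufficiently deep peripherally finite fillings of $(G,\mc P_K)$:
\begin{enumerate}
\item\label{st:special} $\ol G$ is hyperbolic and virtually special, and $\ol W$ is quasiconvex for each $W\in\mc W$;
\item\label{st:words} $\mc L(\nu,\tau)$ is embedded in $\ol G$;
\item\label{st:Z} $Z$ embeds in $\ol G$ with almost malnormal image, and $\mu_{\ol G}(k)\le\mu_G(k)$ for $k=1,\ldots,n$; and
\item\label{st:K} $\ol K$ is quasiconvex, has smaller height than $K$, and avoids $\ol a$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first part of \eqref{st:special} is Theorem \ref{t:MSQT}. By Lemma \ref{l:deep} and Theorem \ref{t:wide}\eqref{w:qc}, each $\ol W$ is relatively quasiconvex. The peripheral subgroups of $\ol G$ are finite, so $\ol W$ is quasiconvex.

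Each member of $\mc P_K$ is virtually contained in $K$, and so avoids $a$. Thus \eqref{st:words} follows from Lemma \ref{l:words}.

For the same reason, $\mc P=\mc P_K\cup\{Z\}$ is almost malnormal. We may regard $\ol G$ as a filling of $(G,\mc P)$ with $N_Z=\{1\}$, and from now on $X$ and $\ol X$ are the cusped spaces for this larger peripheral structure. Peripheral subgroups of relatively hyperbolic groups are almost malnormal, so \eqref{st:Z} follows from Theorem \ref{t:fill} and Lemma \ref{l:morse}.

By Theorem \ref{t:height}, it remains to show that $\ol K$ avoids $\ol a$. Suppose that $h=x\ol a^jx^{-1}\in\ol K$ with $j\ne0$. As $i\to\infty$, geodesics in $\ol X$ from $1$ to $h^i$ go arbitrarily deep into the horoball over $x\ol Z$. By Lemma \ref{l:deep} and Theorem \ref{t:wide}\eqref{w:shadow}, there are geodesics in $X$ with endpoints in $K$ which go arbitrarily deep into horoballs over cosets of $Z$. By Lemma \ref{l:penetrate}, some conjugate of $Z$ has infinite intersection with $K$. This contradicts the assumption that $K$ avoids $a$.
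\end{proof}

\section{Trees in a product}\label{s:product}

A word which survives all of our fillings by way of Lemma \ref{l:words} must be interrupted by longer and longer powers of $a$, along which no branching is possible. With two words available, one can record the branching while the other writes such a power. The second word is subject to the same interruptions, which leads to a recursion.

\begin{proposition}\label{p:stacks}
Let $1\le\nu_1\le\nu_2\le\cdots$ be integers. There are integers $\tau_h$, with $\tau_h$ depending only on $\nu_1,\ldots,\nu_h$, for which the following holds. Let $\mc L_\infty$ be the language of words in which, for every $h$, each subword of length $\tau_h$ contains $a^{\nu_h}$. Then there is an injective map $t\colon\{a,b\}^*\to\mc L_\infty\times\mc L_\infty$ which is $3$--Lipschitz for the sum of the metrics $d_F$.
\end{proposition}
\begin{proof}
We think of a word as a stack whose top is its last letter. We define procedures $\Pi_j(A,B)$, which read letters from an input word and act on two stacks $A$ and $B$. The procedure $\Pi_0(A,B)$ reads one letter and pushes it onto $A$. For $j\ge1$, the procedure $\Pi_j(A,B)$ has four stages.
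\begin{enumerate}
\item[(i)] Repeat $\nu_j$ times: run $\Pi_{j-1}(A,B)$, then push $a$ onto $B$.
\item[(ii)] Repeat $\nu_j$ times: run $\Pi_{j-1}(B,A)$, then push $a$ onto $A$.
\item[(iii)] Repeat until $B$ has its original length: run $\Pi_{j-1}(A,B)$, then move the top letter of $B$ onto $A$.
\item[(iv)] Run $\Pi_{j-1}(A,B)$.
\end{enumerate}
By induction, $\Pi_j(A,B)$ never disturbs the letters present when it starts. When it stops, $B$ is unchanged and a word has been appended to $A$. Call this word a \emph{$j$--output}. It has the form
\begin{equation}\label{e:output}
\Theta^{\nu_j}\,a^{\nu_j}\,(\Theta y)\cdots(\Theta y)\,\Theta ,
\end{equation}
where each $\Theta$ stands for some $(j-1)$--output and each $y$ for some letter. Its length $\theta_j$ depends only on $\nu_1,\ldots,\nu_j$. No letter is ever discarded, so at each moment of the run at most $\theta_j$ letters have been added to the two stacks. We set $\tau_h=8\theta_h$.

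Run $\Pi_J$ on two empty stacks. For a word $w$ no longer than the input required by $\Pi_J$, let $t_J(w)$ be the pair of stacks just after $w$ has been read and its last letter pushed. The sequence of operations does not depend on the input. The total length of the stacks increases with $|w|$, so $t_J(w)$ determines $|w|$. This in turn determines the position occupied by each letter of $w$. Hence $t_J$ is injective. Each run begins and ends with a call to $\Pi_0$, so there is just one other operation between consecutive calls to $\Pi_0$. Hence $t_J$ is $3$--Lipschitz.

We claim that both stacks lie in $\mc L_\infty$. Fix $h\ge1$. If $J\le h$, the stacks are shorter than $\tau_h$, so assume that $J>h$. A \emph{block} is an $h$--output or a power $a^i$ with $i\ge\nu_h$. By \eqref{e:output}, every block contains $a^{\nu_h}$. A \emph{chain} is a word obtained from a non-empty sequence of blocks by inserting at most one letter between each consecutive pair. By \eqref{e:output} and induction, every $j$--output with $j\ge h$ is a chain. A subword of a chain which does not contain $a^{\nu_h}$ contains no whole block, and so has length at most $2\theta_h+1$.

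When a letter is read, one run of each $\Pi_j$ with $j\le J$ is in progress. Either stack can be written as
\[
u_Ju_{J-1}\cdots u_{h+1}v ,
\]
where $u_j$ is what the current run of $\Pi_j$ had placed on it before making its current call to $\Pi_{j-1}$, and $|v|\le\theta_h$. If this stack is the first argument of that run of $\Pi_j$, then $u_j$ is a prefix of a word \eqref{e:output}, and is empty or begins with a whole $(j-1)$--output. If it is the second argument, then $u_j$ is a prefix of a word $a^{\nu_j}\Theta^{\nu_j}$. In both cases $u_j$ is a prefix of a chain, and is either a power of $a$ or contains $a^{\nu_h}$.

Let $\zeta$ be a subword of the stack not containing $a^{\nu_h}$. Those $u_j$ which lie entirely inside $\zeta$ are consecutive and are powers of $a$, so their total length is less than $\nu_h\le\theta_h$. The rest of $\zeta$ consists of at most two pieces, each lying in some $u_j$ or in $v$. Therefore
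\[
|\zeta|\le\theta_h+2(2\theta_h+1)<\tau_h ,
\]
which proves the claim.

Any given $w$ is in the domain of $t_J$ for all large $J$, and $t_J(w)$ has total length at most $3|w|$. So a subsequence of the $t_J$ converges pointwise, and the limit is the required map.
\end{proof}

\section{Application to supramenability and cut points}\label{s:application}

We can now prove Theorem \ref{t:main}, and with it Corollaries \ref{c:Ros} and \ref{c:cones}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $Z$ be the maximal virtually cyclic subgroup containing $g$. It is almost malnormal. Since $G$ is non-elementary, there are a positive power $a$ of $g$ and a conjugate $b$ of $a$ which freely generate a quasiconvex subgroup. Choose $S$ to contain $a$ and $b$. Then $\mc L_0=\{a,b\}^*$ is embedded in $G$. We may assume that $\mc W$ contains the trivial subgroup.

We construct epimorphisms $G=G_0\to G_1\to\cdots$ between virtually special hyperbolic groups, integers $1=\nu_0\le\nu_1\le\cdots$, and finite-index subgroups $E_n\unlhd G_n$ with $E_0=E$. Let $\tau_n$ be determined by $\nu_1,\ldots,\nu_n$ as in Proposition \ref{p:stacks}, and let $\mc L_n=\mc L_{n-1}(\nu_n,\tau_n)$. We require the following for each $n\ge1$.
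\begin{enumerate}
\item[(a)] $\mc L_n$ is embedded in $G_n$.
\item[(b)] $Z$ embeds in $G_n$ with almost malnormal image, and $\mu_{G_n}(k)\le\mu_{G_{n-1}}(k)$ for $k=1,\ldots,n$.
\item[(c)] The kernel of $G_{n-1}\to G_n$ lies in $E_{n-1}$, and $E_n$ lies in the image of $E_{n-1}$.
\item[(d)] The image $W_n$ of each $W\in\mc W$ is quasiconvex, and $W_nE_n$ contains no element of $G_n\smallsetminus W_n$ of length at most $n$.
\end{enumerate}

The construction proceeds in rounds $L=1,2,\ldots$. At the start of round $L$, use Proposition \ref{p:trap} to choose a quasiconvex $L$--trap $K$ in the current group which avoids $a$. As long as the image of $K$ in the current group $G_{n-1}$ is infinite, apply Proposition \ref{p:step} to that image. To do so, first choose $\nu_n\ge\nu_{n-1}$ large enough. This determines $\tau_n$. Then choose a sufficiently deep peripherally finite filling $G_n$ whose filling kernels lie in $E_{n-1}$. Quasiconvex subgroups of $G_n$ are separable, so there is an $E_n$ satisfying (c) and (d).

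By Proposition \ref{p:step}\eqref{st:K}, the image of $K$ remains quasiconvex, continues to avoid $a$, and loses height at each step. After finitely many steps it is finite. We end the round with a step in which $G_n=G_{n-1}$ and $\nu_n=\nu_{n-1}$, so that every round contains at least one step.

Let $M$ be the direct limit of the $G_n$. For each $L$, it is a quotient of one of the $G_n$ in which an $L$--trap has finite image. So $M$ contains no $L$--tree for any $L$, and is supramenable by Lemma \ref{l:tree}.

By (a), the language $\mc L_\infty=\bigcap\mc L_n$ injects into every $G_n$, and hence into $M$. Proposition \ref{p:stacks} therefore gives a $3$--tree in $M\times M$. By Lemma \ref{l:tree}, the group $M\times M$ is not supramenable. The same tree shows that the ball of radius $3n$ in $M$ has at least $2^{n/2}$ elements, so $M$ has exponential growth.

By (b), the subgroup $Z$ embeds in $M$. Let $k\ge1$ be an integer, and let $p$ be a finite $k$--path in $M$ with endpoints in $Z$. For large $n$ it lifts to a $k$--path in $G_n$ with endpoints in $Z$. So $p$ lies within $\mu_{G_n}(k)\le\mu_{G_k}(k)$ of $Z$, and this last bound depends only on $k$. Applying this to geodesics shows that $Z$ is undistorted in $M$, so the powers of $g$ form a quasigeodesic. Every quasigeodesic is uniformly close to a $k$--path with the same endpoints, with $k$ depending only on its constants. Since $\langle g\rangle$ has finite index in $Z$, the image of $g$ is Morse.

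Finally, (c) implies that each map $G_n\to G_n/E_n$ factors through $M$. Taking $n=0$ gives $\ker(G\to M)\le E$. Let $W\in\mc W$, and let $x\in M$ lie outside the image of $W$. For large $n$, the element $x$ has a lift to $G_n\smallsetminus W_n$ of length at most $n$. By (d), the finite quotient $G_n/E_n$ separates $x$ from the image of $W$. Thus this image is separable. The case $W=\{1\}$ shows that $M$ is residually finite.
\end{proof}

\end{document}
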